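\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\ol}{\overline}
\newcommand{\hh}{\hat h}
\newcommand{\htop}{\hat h^{\mathrm{top}}}
\DeclareMathOperator{\Li}{Li}
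\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\title{Motivic polylogarithms have the Bogomolov property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonzero sum of $r$ motivic multiple polylogarithms of weight $m\geq2$, with algebraic arguments and taken modulo products, has height bounded below in terms of $m$ and $r$ alone. In particular, the Borel regulator of such an element of $K_{2m-1}(F)$ grows at least linearly with the degree of $F$. We deduce this from a height inequality for families over a base of any dimension.
\end{abstract}

\section{Introduction}

The Bogomolov conjecture for tori, proved by Zhang \cite{Zhang}, says that on an irreducible subvariety of $\Gm^N$ other than a torsion coset, the Weil height $h$ is bounded away from zero on a dense open set. For example, $h(x)+h(1-x)$ is either zero or at least an absolute constant, whose best value was found by Zagier \cite{Zagier}. The dilogarithm motive is built from the Kummer classes $x$ and $1-x$, so this example concerns a family of mixed Tate motives: \textit{the weight one classes of a general fiber cannot all be small.} It gives no information about a single class of higher weight, such as $\sum_i\pm\Li_2(x_i)$, in which large terms may nearly cancel.

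We prove the Bogomolov property for such classes, in every weight. For a number field $F$, let $\fL(F)$ be the graded pro-nilpotent Lie algebra governing mixed Tate motives over $F$, and let $\cL(F)=\bigoplus_{n\geq1}\cL_n(F)$ be the dual Lie coalgebra \cite{DG}. Thus $\cL_1(F)=F^\times\otimes\Q$, and the kernel of the cobracket on $\cL_n(F)$ is $K_{2n-1}(F)\otimes\Q$. Any $a_0,\dots,a_{m+1}\in F$ define a motivic iterated integral $I(a_0;a_1,\dots,a_m;a_{m+1})\in\cL_m(F)$, and up to sign every multiple polylogarithm is of this form \cite{Gon}. An element has \textit{length at most $r$} if it is a sum of at most $r$ terms $\pm I(a_0;\dots;a_{m+1})$.

By a place $v$ of $F$ we mean either an absolute value extending some $|\cdot|_p$, or an embedding $F\to\bC$. Let $dv$ give these mass $[F_v:\Q_p]/[F:\Q]$ and $1/[F:\Q]$ respectively. We have functionals $\delta_{v,n}:\cL_n(F)\to\R$, which we regard as real points of $\fL(F)$. Namely $\delta_{v,1}=\log|\cdot|_v$, while for $n\geq2$ the functional $\delta_{v,n}$ is the real period if $v$ is an embedding (see \S\ref{sec:tate}) and is zero if $v$ is finite. The \textit{height} of $\xi\in\cL_m(F)$ is
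\begin{equation}\label{eq:height}
\hh(\xi)=\sum_{k=1}^m\ \sum_{n_1+\dots+n_k=m}\int\Big|\xi\big([\delta_{v_1,n_1},[\delta_{v_2,n_2},\dots,\delta_{v_k,n_k}]\dots]\big)\Big|\,dv_1\cdots dv_k.
\end{equation}
This is a norm which is unchanged by extending $F$. For $m=1$ it is twice the Weil height.

\begin{thm}\label{thm:gap}
For all $m\geq2$ and $r\geq1$ there is an $\varepsilon(m,r)>0$ such that $\hh(\xi)\geq\varepsilon(m,r)$ for every number field $F$ and every nonzero $\xi\in\cL_m(F)$ of length at most $r$. In particular, if such a $\xi$ lies in $K_{2m-1}(F)\otimes\Q$, then its regulators satisfy
$$\sum_{\sigma:F\to\bC}|\delta_{\sigma,m}(\xi)|\geq\varepsilon(m,r)\,[F:\Q].$$
\end{thm}

For $m=2$ the last assertion involves only the Bloch--Wigner function $D$. It says that if $\sum_{i=1}^r x_i\wedge(1-x_i)=0$, then the average of $|\sum_iD(\sigma x_i)|$ over all embeddings $\sigma$ is either zero or at least $\varepsilon(2,r)$. We know of no earlier bound of this kind for arbitrary $r$ in any weight $m\geq2$, and we have not seen the statement formulated in print.

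Theorem \ref{thm:gap} comes from an inequality in families. Let $X$ be an integral variety over $\Q$, and let $\xi$ be a formal $\Q$-linear combination of weight $m$ iterated integrals with arguments in $\Q(X)$. For general $x$, the $(m-1)$-fold cobracket of $\xi(x)$ is the specialization of a tensor in $(\Q(X)^\times\otimes\Q)^{\otimes m}$, the \textit{symbol} of $\xi$. Choose functions $f_1,\dots,f_s$ giving a basis of the smallest subspace whose $m$th tensor power contains the symbol. We call these the \textit{letters} of $\xi$.

\begin{thm}\label{thm:family}
Suppose $m\geq2$. There are a dense open $X^\circ\subset X$ and an $\varepsilon>0$ such that either $\xi(x)=0$ for all $x\in X^\circ(\ol\Q)$, or
$$\hh(\xi(x))\geq\varepsilon\Big(1+\sum_{i=1}^s h(f_i(x))\Big)^m\qquad\text{for all }x\in X^\circ(\ol\Q).$$
\end{thm}

\begin{remark}\leavevmode
\begin{enumerate}
\item Both theorems fail for $m=1$, as $2^{1/n}$ shows. The dependence on $r$ is also necessary, since $\sum_{y^r=x}\Li_m(y)=r^{1-m}\Li_m(x)$.
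\item The ingredients of \eqref{eq:height}, namely local monodromy at finite places and Deligne's splitting at infinite ones, are those of Kato's heights of mixed motives \cite{Kato}. His height is attached to a whole motive, and so remains large when the terms of $\xi$ cancel. The brackets in \eqref{eq:height} make $\hh$ depend on $\xi$ alone.
\item The closest results we know in families are the asymptotic formulas over curves reported in \cite[\S5]{Kato}, and the height inequality of Gao--Zhang \cite{GZ} for Ceresa and Gross--Schoen cycles. Both allow an additive error. Theorem \ref{thm:family} has none, and this is what yields a gap.
\item Our constants come from a compactness argument and are not explicit. The proof uses all embeddings at once, so it says nothing about an individual period. Nor does it treat motives whose graded pieces are not Tate, such as those in the relative Bogomolov conjecture for abelian schemes.
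\end{enumerate}
\end{remark}

\section{Background}

Varieties are integral and are over $\Q$ unless stated otherwise. If $X$ is smooth with field of constants $k$, then the connected components of $X(\bC)$ are the $X_\tau(\bC)$ for $\tau:k\to\bC$. For $\lambda\in F^\times\otimes\R$ we put $\|\lambda\|=\int\big|\log|\lambda|_v\big|\,dv$. This is a norm by Dirichlet's unit theorem, and it equals $2h$ on $F^\times$.

A sequence $x_n\in X(\ol\Q)$ is \textit{generic} if every proper closed subset contains only finitely many terms. There are countably many closed subsets, so a bound which fails on every dense open set fails along a generic sequence. A generic sequence has \textit{bounded height} if $h(f(x_n))$ is bounded for each $f\in\Q(X)$.

\subsection{Tate systems}\label{sec:tate}

Let $M$ be a mixed Hodge structure of Tate type. Put $V=\bigoplus_n\Hom(\Q(n),\mathrm{gr}^W_{-2n}M)$, and identify $V_\bC$ with $\mathrm{gr}^WM_\bC$ using $\Q(n)_\bC=\bC$. The Hodge filtration and its conjugate each split the weight filtration, giving isomorphisms $a,a':V_\bC\to M_\bC$. The unipotent operator $S=a^{-1}a'$ is functorial and compatible with tensor products. Betti conjugation inverts $S$, and it differs from the conjugation of $V_\bC$ by $(-1)^n$ in degree $n$. Hence
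\begin{equation}\label{eq:delta}
\log S=2\sum_{n\geq1}i^{\,n-1}\delta_n
\end{equation}
with $\delta_n$ real of degree $n$. Applied to the Hodge realization at $\sigma:F\to\bC$, this defines the real periods $\delta_{\sigma,n}$. On $K_{2n-1}(F)$ they are the regulators up to a nonzero constant, and $\delta_{\sigma,2}(\Li_2(x))=D(\sigma x)$; see \cite{BD,DG}.

\begin{lemma}\label{lem:norm}
If $\xi\in\cL_m(F)$ and $\hh(\xi)=0$, then $\xi=0$.
\end{lemma}

\begin{proof}
The functional $\xi$ factors through a finite-dimensional graded quotient $\fL'$ of $\fL(F)$, and kills the subalgebra of $\fL'_\R$ generated by the $\delta_{v,n}$. If this subalgebra were proper, then by nilpotence it would be killed by a nonzero homogeneous character of $\fL'_\R$. That character would be a nonzero element of $K_{2n-1}(F)\otimes\R$ annihilated by every $\delta_{v,n}$. This contradicts Dirichlet's theorem if $n=1$, and Borel's injectivity of the regulator \cite{Borel} if $n\geq2$.
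\end{proof}

We now isolate the properties of a family that we will use. If $\fu=\bigoplus_{n\geq1}\fu_n$ is a finite-dimensional graded Lie algebra over $\Q$, we write $\langle L\rangle$ for the subalgebra generated by a subspace $L$. We put $\fg=\langle\fu_1\rangle$, and let $G\subset U$ be the unipotent groups of $\fg\subset\fu$.

\begin{definition}
Let $X$ be a smooth variety. A \textit{Steinberg pair} on $X$ consists of such a Lie algebra $\fu$ and a linear map $u:\fu_1^\vee\to\cO(X)^\times\otimes\Q$, with the following property. For every $\eta\in\fu_2^\vee$, the map $\Lambda^2u$ sends the form $\eta([\cdot,\cdot])$ to a $\Q$-linear combination of elements $f\wedge(1-f)$ with $f\in\Q(X)$. Equivalently, it sends the form to zero in $K_2(\Q(X))\otimes\Q$.

Let $\omega=\dlog u$, a $\fu_1$-valued $1$-form. A \textit{Tate system} is a Steinberg pair together with a real analytic map $S:X(\bC)\to U(\bC)$ of the form \eqref{eq:delta}, where $\delta_n$ takes values in $\fu_{n,\R}$, such that
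\begin{equation}\label{eq:ode}
\delta_1=\log|u|\qquad\text{and}\qquad dS=\omega S+S\ol\omega.
\end{equation}
\end{definition}

Since $\dlog f\wedge\dlog(1-f)=0$, the values of $\omega$ on any one tangent space commute with each other.

For $x\in X(F)$ put $\delta_{v,1}(x)=\log|u(x)|_v$. For $n\geq2$ put $\delta_{\sigma,n}(x)=\delta_n(\sigma x)$ at embeddings and $\delta_{v,n}(x)=0$ at finite places. Given $\xi\in\fu_m^\vee$, formula \eqref{eq:height} now defines a function $\hh_\xi$ on $X(\ol\Q)$. We write $\htop_\xi$ for its term with $k=m$, which makes sense for any Steinberg pair. The symbol of $\xi$ is the image under $u^{\otimes m}$ of the multilinear form $\xi([w_1,[w_2,\dots,w_m]\dots])$ on $\fu_1$, and letters are defined as before.

\begin{lemma}\label{lem:system}
Let $\xi$ be as in Theorem \ref{thm:family}. After shrinking $X$, there are a Tate system on $X$ and an element of $\fu_m^\vee$, again denoted $\xi$, which has the same symbol and satisfies $\hh_\xi(x)=\hh(\xi(x))$ for all $x\in X(\ol\Q)$.
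\end{lemma}

\begin{proof}
Taking direct sums, we may treat a single iterated integral. Let $z_1,\dots,z_N$ be the distinct functions among its arguments. Shrink $X$ so that it is smooth and the $z_i-z_j$ are units. By pulling back, we may assume that $X$ is the configuration space with coordinates $z_1,\dots,z_N$.

Consider the unipotent path torsor of $\mathbb A^1\setminus\{z_1,\dots,z_N\}$ between the standard tangential base points at $a_0$ and $a_{m+1}$, truncated in length $m$. It gives a variation of mixed Hodge structure of Tate type on $X(\bC)$ with constant graded $V$. The fiber at $x\in X(F)$ is the realization of a mixed Tate motive \cite[Th\'eor\`eme 4.4]{DG}. Let $\fu$ be the Lie algebra of endomorphisms of $V$ of positive degree. The motive is a homomorphism $\rho_x:\fL(F)\to\fu$, and by definition $I(a_0;\dots;a_{m+1})(x)$ is the composite of $\rho_x$ with a fixed matrix entry $\xi\in\fu_m^\vee$.

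By Goncharov's coproduct formula \cite[Theorem 1.2]{Gon}, the degree one entries of $\rho_x$ are fixed combinations of the classes $I(a;b;c)=(c-b)/(a-b)$, where $a,b,c$ are among the $z_i$ and vanishing factors are omitted. This defines $u$, with image in the span of the $z_i-z_j$. The fiberwise operators $S$ define a map to $U(\bC)$, and $\rho_x(\delta_{v,n})=\delta_{v,n}(x)$ by functoriality. So the heights and symbols agree.

By Griffiths transversality, the connection matrix in the trivialization $a$ has pure degree one. It can therefore be read off from the Kummer subquotients, and the connection is $d-\omega$. In the trivialization $a'$ it is then $d+\ol\omega$, which gives \eqref{eq:ode}. Finally, flatness says that the image of $\eta([\cdot,\cdot])$ is killed by $\dlog\wedge\dlog$. By Arnold \cite{Arnold}, the relations among the wedge products of the $\dlog(z_i-z_j)$ are spanned by the elements $f\wedge(1-f)$ with $f=(z_i-z_j)/(z_i-z_l)$.
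\end{proof}

We call a Steinberg pair or Tate system \textit{reduced} if $u$ is injective and $\Q(X)$ is algebraic over the field generated by the functions with class in the image of $u$.

\begin{lemma}\label{lem:reduced}
Let $\xi\in\fu_m^\vee$ belong to a Tate system, with $m\geq2$. On a dense open subset of $X$, the function $\hh_\xi$ and the symbol are pulled back along a dominant map from those of a reduced Tate system with no larger $\dim\fu_1$. The same holds for Steinberg pairs and $\htop_\xi$.
\end{lemma}

\begin{proof}
Replacing $\fu_1$ by the annihilator of $\ker u$ makes $u$ injective. Let $K$ be the algebraic closure in $\Q(X)$ of the field generated by its image. After shrinking, there is a smooth surjection $X\to X'$ with geometrically connected fibers such that $\Q(X')=K$ and $u$ is defined on $X'$. By \eqref{eq:ode}, $S$ is constant on the fibers and so descends. The Steinberg condition descends because $K_2\otimes\Q$ is injective under field extensions, by specialization and transfer.
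\end{proof}

\subsection{Boundary vectors}

Fix a Steinberg pair on $X$, and a smooth compactification $\ol X$ with simple normal crossing boundary. Each boundary divisor $E$ defines a residue $w_E=\mathrm{ord}_E\circ u\in\fu_1$. A \textit{boundary vector} is a complex linear combination of the residues of divisors having a common point. The set of boundary vectors is stable under $\mathrm{Aut}(\bC)$.

\begin{lemma}\label{lem:valuation}
Suppose $X$ is affine, and let $|\cdot|$ be a multiplicative ultrametric seminorm on $\cO(X)$ which is trivial on $\Q$. Then $\log|u|\in\fu_{1,\R}$ is a boundary vector.
\end{lemma}

\begin{proof}
The seminorm has a center $z\in\ol X$ by properness. Let $t_j$ be local equations of the boundary divisors $E_j$ through $z$. Every unit on $X$ is a monomial in the $t_j$ times a unit at $z$, so $\log|u|=\sum_j\log|t_j|\cdot w_{E_j}$.
\end{proof}

Now suppose we have a Tate system. Let $*$ be the antiholomorphic anti-automorphism of $U(\bC)$ given on $\fu_{n,\bC}$ by $Z^*=(-1)^{n-1}\ol Z$. It preserves $G(\bC)$. If $\Phi$ is a $G(\bC)$-valued solution of $d\Phi=\omega\Phi$ on the universal cover of $X_\tau(\bC)$, then $d\Phi^*=\Phi^*\ol\omega$. So \eqref{eq:ode} gives
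\begin{equation}\label{eq:factor}
S=\Phi\,C\,\Phi^*\qquad\text{for a constant }C\in U(\bC).
\end{equation}

\begin{lemma}\label{lem:normal}
Let $\fn$ be an ideal of $\fg_\bC$ which is generated as a Lie algebra by boundary vectors. Then $S(y)$ normalizes $\fn$ for all $y\in X(\bC)$.
\end{lemma}

\begin{proof}
Let $y\in X_\tau(\bC)$, and let $w\in\fn$ be a boundary vector. The divisors defining $w$ have a common point $z\in\ol X_\tau(\bC)$. Near $z$, the flat connection $d-\omega$ has logarithmic poles along divisors $t_j=0$, with commuting nilpotent residues $w_j$ whose span contains $w$. It therefore has a solution $\Phi=P\exp(\sum_jw_j\log t_j)$, with $P$ holomorphic at $z$ and $G(\bC)$-valued.

Since $S$ is single-valued, the corresponding constant $C$ commutes with each $\exp(2\pi iw_j)$. Hence $\Ad(C)w=w$. Continuing $\Phi$ to $y$, we get $S(y)=g_1Cg_2$ with $g_1,g_2\in G(\bC)$. Thus $\Ad(S(y))$ carries $w'=\Ad(g_2^{-1})w$ to $\Ad(g_1)w\in\fn$.

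As $\fn$ is an ideal and is generated in degree one, we have $w'\in w+[\fn,\fn]$. So the elements $w'$ also generate $\fn$, and the lemma follows.
\end{proof}

\subsection{Galois orbits of bounded height}

Let $X$ be smooth and affine of dimension $d$, and let $x_n$ be a generic sequence of bounded height. Let $\nu_n$ be the uniform probability measure on the conjugates of $x_n$ in $X(\bC)$. For $f\in\cO(X)$ we have $\int\log^+|f|\,d\nu_n\leq h(f(x_n))$, so the $\nu_n$ are tight. Passing to a subsequence, they converge weakly to a probability measure $\nu$, which gives equal mass to the components of $X(\bC)$.

The next lemma is an auxiliary polynomial argument of the kind used by Bombieri--Pila \cite{BP}.

\begin{lemma}\label{lem:thin}
If $Z\subset X(\bC)$ is a locally closed complex submanifold of dimension less than $d$, then $\nu(Z)=0$.
\end{lemma}

\begin{proof}
Let $\psi$ be a holomorphic map to $X(\bC)$ from a neighborhood of the closed unit polydisc in $\bC^{d-1}$, and let $K$ be the image of the closed polydisc of radius $1/2$. It suffices to show that $\nu(K)=0$. Choose algebraically independent $z_1,\dots,z_d\in\cO(X)$ and fix $B\geq1$. The constants $c_i$ below are independent of $B$ and $N$.

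There are at least $e^{N^{d+1}}$ polynomials $P\in\Z[z_1,\dots,z_d]$ of degree less than $N$ in each variable with coefficients in $[0,e^N]$. All Taylor coefficients of $P\circ\psi$ are bounded by $e^{c_1N}$. Recording those of order less than $BN$ to within $2^{-BN}$ leaves only $e^{O_B(N^d)}$ possibilities. So for large $N$, some difference $P\neq0$ of two such polynomials satisfies
$$|P|<e^{c_2N}2^{-BN}$$
on $K$, and hence on an open neighborhood of $K$. For large $n$ we have $P(x_n)\neq0$. Apply the product formula, using this estimate in the neighborhood and the trivial estimate at all other places. As the height is bounded, letting $n\to\infty$ gives $\nu(K)BN\log2\leq c_3N$. Now let $B\to\infty$.
\end{proof}

We will also need a form of Zhang's theorem for monomials with real exponents. The use of Ax's method for irrational subgroups goes back to Habegger \cite{Hab}, and equidistribution for real divisors is used in a similar way by DeMarco--Mavraki \cite{DM}. We rely on two published results.

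\begin{itemize}
\item (Ax \cite[Lemma 4]{Ax}.) If $E$ is algebraically closed in a field $K$ of characteristic zero, then $\dlog:E\otimes(K^\times/E^\times)\to\Omega_{K/E}$ is injective.
\item (Yuan--Zhang \cite[Theorems 5.3.3 and 5.4.3]{YZ}.) Let $\ol L$ be a nef adelic line bundle of positive geometric degree on a $d$-dimensional quasi-projective variety over a number field. If a generic sequence has $h_{\ol L}(x_n)\to0$, then at each place its Galois orbits equidistribute to $c_1(\ol L)^d/\deg L$.
\end{itemize}

\begin{proposition}\label{prop:small}
Let $X$ be geometrically integral over a number field $k\subset\bC$, and let $x_n$ be a generic sequence of bounded height. Let $\lambda_1,\dots,\lambda_e\in k(X)^\times\otimes\R$ be linearly independent, with $\|\lambda_j(x_n)\|\to0$ for all $j$. Then $\dlog\lambda_1\wedge\dots\wedge\dlog\lambda_e\neq0$ on $X\otimes_k\bC$.
\end{proposition}

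\begin{proof}
We induct on $d=\dim X$. If $d=0$ then $e=0$, since $\|\cdot\|$ is a norm. In general, let $A$ be the span of the $\lambda_j$, and let $K$ be the function field of $X\otimes_k\bC$. Let $\Theta\subset\mathrm{Der}_\bC(K)$ be the annihilator of $\dlog A$.

\medskip\noindent\emph{Case 1: $\Theta\neq0$.}
The field of constants $E$ of $\Theta$ is a proper subfield of $K$, and is algebraically closed in $K$. So $k'=k(X)\cap E$ has transcendence degree less than $d$. Change basis so that $\lambda_1,\dots,\lambda_a$ span $A\cap(k'^\times\otimes\R)$. By induction, applied to a model of $k'$, the forms $\dlog\lambda_1,\dots,\dlog\lambda_a$ are independent over $K$. They vanish in $\Omega_{K/E}$, so it suffices to show that the remaining forms are independent in $\Omega_{K/E}$.

If not, take a shortest relation $\sum_{j>a}g_j\dlog\lambda_j=0$ there, with some $g_j=1$. The Lie derivative along any $\theta\in\Theta$ kills each $\dlog\lambda_j$. Applying it gives a shorter relation, so all $g_j$ lie in $E$. By Ax's lemma the $\lambda_j$ with $j>a$ are dependent in $E\otimes(K^\times/E^\times)$, and hence already in $\R\otimes(K^\times/E^\times)$. This contradicts the choice of basis.

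\medskip\noindent\emph{Case 2: $\Theta=0$.}
We may assume that $\dlog\lambda_1\wedge\dots\wedge\dlog\lambda_d\neq0$, and must show that $e=d$. Shrink $X$ so that it is smooth and affine and all functions involved are units.

Let $\kappa=(\kappa_1,\dots,\kappa_d)\in A^d$ be any tuple with $\Omega_\kappa=\bigwedge_j\dlog\kappa_j\neq0$. Approximate it by tuples $\kappa'$ with rational exponents, and let $q$ be a large common denominator. The functions $\sum_j\big|\log|\kappa'_j|_v\big|$ are the Green functions of a nef adelic divisor: it is $1/q$ times the pullback under $q\kappa':X\to\Gm^d$ of the toric boundary of $(\mathbb P^1)^d$ with its canonical metric. Changing $\kappa'$ by $\epsilon$ changes these functions by at most $O(\epsilon)$ times the Green function of a boundary divisor of $X$. So they converge in the boundary topology to a nef adelic divisor $\ol L_\kappa$, whose height is $\sum_j\|\kappa_j(x)\|$.

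The geometric degree of $\ol L_\kappa$ is the limit of $2^dd!\,q^{-d}\deg(q\kappa')$, and this is positive. Indeed, near a point where $\Omega_\kappa\neq0$, the maps $\log\kappa'$ are biholomorphic onto open sets containing a fixed ball. That ball contains $\gg q^d$ points of a coset of $(2\pi i/q)\Z^d$, and these give isolated points of a single fiber of $q\kappa'$.

By Yuan--Zhang, the orbits of the $x_n$ under $\mathrm{Gal}(\ol k/k)$ equidistribute to a probability measure $\nu$ proportional to $\big(dd^c\sum_j\big|\log|\kappa_j|\big|\big)^d$. The potential is continuous, so $\nu$ charges no proper analytic subset. Where $\Omega_\kappa\neq0$, the measure $\nu$ is a constant multiple of $|\Omega_\kappa|$ on the real $d$-manifold $|\kappa_1|=\dots=|\kappa_d|=1$. On the other hand, $\nu$ does not depend on $\kappa$.

Choose $y\in\operatorname{supp}\nu$ at which $z_j=\log\lambda_j$, for $j\leq d$, are local coordinates. Near $y$, the measure $\nu$ is a multiple of Lebesgue measure on $R=\{\re z=0\}$. Let $\lambda\in A$, and write $\log\lambda=\phi(z)$. Take $\kappa$ to be $(\lambda_1,\dots,\lambda_d)$ with $\lambda_j$ replaced by $\lambda_j+t\lambda$, for a small real $t\neq0$. Comparing supports gives $\re\phi=0$ on $R$ near $y$, so $\partial_j\phi$ is real there. Comparing densities shows that $1+t\,\partial_j\phi$ is constant there. Hence each $\partial_j\phi$ is a real constant $a_j$.

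It follows that $\lambda-\sum_{j\leq d}a_j\lambda_j$ has zero logarithmic differential, and so lies in $k^\times\otimes\R$. It also lies in $A$, so its norm is zero. Thus $e=d$.
\end{proof}

\section{Proof of Theorem \ref{thm:family}}

By Lemmas \ref{lem:norm} and \ref{lem:system}, it is enough to prove the following.

\begin{proposition}\label{prop:main}
Let $(\fu,u,S)$ be a Tate system on $X$, let $m\geq2$, and let $\xi\in\fu_m^\vee$ have letters $f_1,\dots,f_s$. There are a dense open $X^\circ\subset X$ and constants $\varepsilon,B>0$ such that:
\begin{enumerate}
\item either $\hh_\xi=0$ on $X^\circ(\ol\Q)$, or $\hh_\xi\geq\varepsilon$ on $X^\circ(\ol\Q)$;
\item $\htop_\xi(x)\geq\varepsilon\big(1+\sum_ih(f_i(x))\big)^m$ for all $x\in X^\circ(\ol\Q)$ with $\sum_ih(f_i(x))\geq B$.
\end{enumerate}
\end{proposition}

We will attach to a generic sequence of small points a subalgebra of $\fu_\R$ killed by $\xi$, and show that it is normalized by $\fu_1$. We begin by taking a limit of the valuations of the sequence, as in the theory of globally valued fields \cite{GVF}.

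Fix a reduced Steinberg pair on a variety $X$ of dimension $d>0$, and regard $\fu_1^\vee$ as a subspace of $\cO(X)^\times\otimes\Q$. Choose a finite set $\cF\subset\Q(X)\setminus\{0,1\}$, stable under $f\mapsto1-f$ and $f\mapsto1/f$, such that every form $\eta([\cdot,\cdot])$ is a combination of the $f\wedge(1-f)$ with $f\in\cF$. After shrinking $X$, choose a closed embedding $X\subset\Gm^N$ whose coordinates $t_i$ include $\cF$ and span a subspace $\Gamma\subset\cO(X)^\times\otimes\Q$ containing $\fu_1^\vee$. Boundary vectors will refer to a fixed compactification of this $X$. Put
$$H(x)=1+\sum_ih(t_i(x)).$$
Give $\Hom(\Gamma,\R)$ the norm $|w|=\sum_i|w(t_i)|$, with unit sphere $\Sigma$. We write $w^\flat\in\fu_{1,\R}$ for the restriction of $w$ to $\fu_1^\vee$. A point $x$ and a place $v$ define $\ell_v(x)\in\Hom(\Gamma,\R)$ by $\lambda\mapsto\log|\lambda(x)|_v$. Likewise we have $\ell(y)$ for $y\in X(\bC)$.

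Let $x_n$ be a generic sequence, and put $H_n=H(x_n)$. Define measures $\mu_n$ on $\Sigma$, of mass at most $2$, by
$$\int\varphi\,d\mu_n=\frac1{H_n}\int_{\ell_v(x_n)\neq0}\varphi\left(\frac{\ell_v(x_n)}{|\ell_v(x_n)|}\right)|\ell_v(x_n)|\,dv.$$
After passing to a subsequence, $\mu_n$ converges weakly to a measure $\mu$, and we are in one of two cases. In the \textit{unbounded case}, $H_n\to\infty$. In the \textit{bounded case}, $H_n$ tends to a finite limit $H_\infty$, and the Galois orbit measures $\nu_n$ converge to a probability measure $\nu$ on $X(\bC)$.

Let $L\subset\fu_{1,\R}$ be the span of the $w^\flat$ for $w\in\operatorname{supp}\mu$. For $\lambda\in\Gamma_\R$ we have
\begin{equation}\label{eq:small}
\lim_{n\to\infty}\frac{\|\lambda(x_n)\|}{H_n}=\int|w(\lambda)|\,d\mu(w).
\end{equation}
We call $\lambda$ \textit{small} if this limit is zero. The small elements of $\fu_{1,\R}^\vee$ are exactly those which vanish on $L$.

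Next we separate the mass which stays inside $X(\bC)$. In the unbounded case put $\mu^{\mathrm{int}}=0$. In the bounded case let $\mu^{\mathrm{int}}$ be the image of the measure $H_\infty^{-1}|\ell|\,\nu$ under $\ell/|\ell|$. In either case, if $R_n\to\infty$ slowly enough, then the contribution to $\mu_n$ of the embeddings with $|\ell_v(x_n)|\leq R_n$ converges to $\mu^{\mathrm{int}}$. We call all other places, including all finite places, \textit{deep}. Their contribution converges to a measure $\mu^\partial$, and $\mu=\mu^{\mathrm{int}}+\mu^\partial$.

\begin{lemma}\label{lem:deep}
Let $w\in\operatorname{supp}\mu^\partial$, and put $\cF_w=\{f\in\cF:w(f)<0\}$. Then no nonzero real linear combination of the classes $1-f$ with $f\in\cF_w$ is small.
\end{lemma}

\begin{proof}
We use a Vandermonde determinant to show that a number of small height cannot be close to $1$ at many places, as in \cite{MW}.

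Suppose $\lambda=\sum_{f\in\cF_w}c_f\cdot(1-f)$ is small and nonzero. Choose $c>0$ and an open neighborhood $\Omega\subset\Sigma$ of $w$ such that $w'(f)\leq-c$ for all $w'\in\Omega$ and $f\in\cF_w$. Put $\beta=\mu^\partial(\Omega)>0$.

Let $\epsilon>0$. By Dirichlet's approximation theorem there are integers $q\geq1$ and $b_f$ with $|b_f-qc_f|\leq\epsilon$. Put $\chi=\prod_f(1-f)^{b_f}$ and $\alpha_n=\chi(x_n)$. Since $q\lambda$ is small, we have
$$\limsup_n h(\alpha_n)/H_n\leq\epsilon.$$
If $\epsilon$ is small enough then the class of $\chi$ in $\Gamma$ is nonzero, so $\chi$ is not a root of unity.

For $k\geq2$ consider
$$P(z)=\det(z^{ij})_{0\leq i,j<k}=\prod_{0\leq i<j<k}(z^j-z^i).$$
This polynomial has degree at most $k^3$ and vanishes to order $T=k(k-1)/2$ at $1$. By Hadamard's inequality it is bounded by $k^{k/2}$ on the unit circle. Therefore $\log|P(\alpha_n)|_v\leq k^3\log^+|\alpha_n|_v$ at finite places, and the same holds at embeddings after adding $\frac k2\log k$. Moreover $P(\chi)$ is a nonzero function, so $P(\alpha_n)\neq0$ for large $n$.

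Let $v$ be a deep place such that $\ell_v=\ell_v(x_n)$ has direction in $\Omega$. Then $|f(x_n)|_v\leq e^{-c|\ell_v|}$ for all $f\in\cF_w$. If $v$ is finite, this gives $|P(\alpha_n)|_v\leq e^{-cT|\ell_v|}$. If $v$ is an embedding, the same bound holds up to a factor depending only on $k$ and $\chi$, and $|\ell_v|>R_n$. So for large $n$ we have $\log|P(\alpha_n)|_v\leq-cT|\ell_v|/2$ at all such places.

Apply the product formula to $P(\alpha_n)$, divide by $H_n\geq1$, and let $n\to\infty$. We obtain
$$\frac{c\beta\,k(k-1)}4\leq k^3\epsilon+\frac k2\log k.$$
Letting $\epsilon\to0$ and then $k\to\infty$ gives a contradiction.
\end{proof}

The next step is a tame symbol computation. The same mechanism produces roots of unity at ideal points of character varieties in \cite{CCGLS}.

\begin{corollary}\label{cor:deep}
If $w\in\operatorname{supp}\mu^\partial$, then $[w^\flat,\fu_{1,\R}]\subset[L,L]$.
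\end{corollary}

\begin{proof}
Let $\eta\in\fu_{2,\R}^\vee$ vanish on $[L,L]$, and put $\lambda=\eta([w^\flat,\cdot])$. We must show that $\lambda=0$. It vanishes on $L$, so it is small. By the Steinberg condition it is a real combination of the contractions
$$\lambda_f=w(f)\cdot(1-f)-w(1-f)\cdot f\in\Gamma_\R,\qquad f\in\cF.$$

The two largest of $\log|f|_v$, $\log|1-f|_v$ and $0$ are equal at a finite place, and differ by at most $\log2$ at an embedding. Since $w$ is a limit of directions of deep places, the two largest of $w(f)$, $w(1-f)$ and $0$ are equal. If all three vanish then $\lambda_f=0$. There are three other cases.
\begin{itemize}
\item If $w(f)<0=w(1-f)$, then $\lambda_f$ is a multiple of $1-f$, and $f\in\cF_w$.
\item If $w(1-f)<0=w(f)$, then $\lambda_f$ is a multiple of $f$, and $1-f\in\cF_w$.
\item If $w(f)=w(1-f)>0$, then $\lambda_f$ is a multiple of $1-1/f$, and $1/f\in\cF_w$.
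\end{itemize}
So Lemma \ref{lem:deep} applies to $\lambda$, and $\lambda=0$.
\end{proof}

\begin{definition}
Let $\xi\in\fu_m^\vee$. A subspace $L'\subset\fu_{1,\bC}$ is \textit{negligible} if it is spanned by boundary vectors, satisfies $[L',\fu_{1,\bC}]\subset[L',L']$, and $\xi$ vanishes on $\langle L'\rangle_m$.
\end{definition}

The second condition says that $\langle L'\rangle$ is an ideal of $\fg_\bC$. If $L'$ and $L''$ are negligible then $\langle L'+L''\rangle=\langle L'\rangle+\langle L''\rangle$, so $L'+L''$ is negligible. Hence there is a largest negligible subspace. It is stable under $\mathrm{Aut}(\bC)$, and is therefore defined over $\Q$.

\begin{proposition}\label{prop:unbounded}
In the unbounded case, if $\htop_\xi(x_n)/H_n^m\to0$, then $L_\bC$ is nonzero and negligible.
\end{proposition}

\begin{proof}
Since the pair is reduced, each $t_i$ is algebraic over the field generated by functions $g_1,\dots,g_a$ giving a basis of $\fu_1^\vee$. Thus $H\ll1+\sum_jh(g_j)$ outside a proper closed subset. So some $g_j$ is not small, and $L\neq0$. We have $\mu=\mu^\partial$, so Corollary \ref{cor:deep} gives $[L,\fu_{1,\R}]\subset[L,L]$. Next,
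$$\int\big|\xi([w_1^\flat,[w_2^\flat,\dots,w_m^\flat]\dots])\big|\,d\mu(w_1)\cdots d\mu(w_m)=\lim_n\frac{\htop_\xi(x_n)}{H_n^m}=0.$$
The integrand is continuous, so it vanishes on $(\operatorname{supp}\mu)^m$. Hence $\xi$ kills $\langle L\rangle_m$.

It remains to show that $w^\flat$ is a boundary vector for each $w\in\operatorname{supp}\mu$. For any fixed $R$, consider the places which are archimedean or lie over a prime at most $R$, and which have $|\ell_v(x_n)|\leq R$. These contribute at most $R(R+1)/H_n\to0$ to $\mu_n$. So $w$ is the limit of the directions of a sequence $\ell_j=\ell_{v_j}(x_{n_j})$ for which either $|\ell_j|\to\infty$, or the $v_j$ are finite with residue characteristic tending to infinity.

For each $g$ in the countable ring $\cO(X)$, the numbers $|g(x_{n_j})|_{v_j}^{1/|\ell_j|}$ are bounded, as $g$ is a Laurent polynomial in the $t_i$. Along a subsequence they converge for every $g$. Under either alternative the limit is a multiplicative ultrametric seminorm which is trivial on $\Q$, and it induces $w$ on $\Gamma$. Now apply Lemma \ref{lem:valuation}.
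\end{proof}

\begin{proposition}\label{prop:bounded}
Suppose the pair underlies a Tate system and $m\geq2$. In the bounded case, if $\hh_\xi(x_n)\to0$, then $\hh_\xi=0$ on $X(\ol\Q)$.
\end{proposition}

\begin{proof}
Let $\fh\subset\fu_\R$ be the graded subalgebra generated by $L$ and by the $\delta_j(y)$ with $y\in\operatorname{supp}\nu$ and $j\geq2$. Then $\fh_1=L$. Since $\mu=\mu^{\mathrm{int}}+\mu^\partial$, the space $L$ is spanned by the $\delta_1(y)$ with $y\in\operatorname{supp}\nu$ and the $w^\flat$ with $w\in\operatorname{supp}\mu^\partial$.

\medskip\noindent\emph{Step 1: $\xi$ vanishes on $\fh_m$.}
Consider the term of $\hh_\xi(x_n)$ indexed by $(n_1,\dots,n_k)$. Up to a power of $H_n$, it is the integral of a fixed nonnegative continuous function against a product measure. This product has a factor $\mu_n$ for each $n_i=1$, and a factor $\nu_n$ for each $n_i\geq2$. Such integrals are lower semicontinuous under weak limits, so the function vanishes on the corresponding product of copies of $\operatorname{supp}\mu$ and $\operatorname{supp}\nu$. That is, $\xi$ kills every nested bracket of generators of $\fh$ of total degree $m$. These brackets span $\fh_m$.

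\medskip\noindent\emph{Step 2: the form $\omega$ is generically surjective modulo $L$.}
The annihilator of $L$ in $\fu_{1,\R}^\vee$ consists of small elements, and $H_n$ is bounded. Apply Proposition \ref{prop:small} to a basis of it, for each embedding of the field of constants. We find that
\begin{equation}\label{eq:onto}
\omega:T_yX\longrightarrow\fu_{1,\bC}/L_\bC\quad\text{is surjective}
\end{equation}
for all $y\in X(\bC)$ outside a complex analytic subset of dimension less than $d$. By Lemma \ref{lem:thin}, this holds for $\nu$-almost every $y$.

\medskip\noindent\emph{Step 3: $\fh$ is normalized by $\fu_1$.}
The set $M=\{y\in X(\bC):\log S(y)\in\fh_\bC\}$ is real analytic and contains $\operatorname{supp}\nu$. Write it as a countable union of real analytic submanifolds $M_\alpha$, on each of which the complex span of $T_yM_\alpha$ in $T_yX$ has constant dimension.

Suppose this dimension is less than $d$. A local parametrization of $M_\alpha$ extends to a holomorphic map of that same constant rank. So $M_\alpha$ locally lies in a complex submanifold of dimension less than $d$, and $\nu(M_\alpha)=0$ by Lemma \ref{lem:thin}. It follows that $\nu$-almost every $y$ satisfies \eqref{eq:onto} and lies on some $M_\alpha$ whose tangent space spans $T_yX$ over $\bC$.

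Fix such a $y$. For $\theta\in T_yM_\alpha$ write $\omega(\theta)=a_\theta+ib_\theta$ with $a_\theta,b_\theta\in\fu_{1,\R}$. Then $a_\theta=d\delta_1(\theta)$ lies in $L$, because $\delta_1$ maps $M$ into $L$. By \eqref{eq:onto}, the $b_\theta$ therefore span $\fu_{1,\R}$ modulo $L$.

Since $S$ maps $M$ into the group $\exp\fh_\bC$, equation \eqref{eq:ode} gives
$$dS(\theta)\,S^{-1}=\omega(\theta)+\Ad(S)\,\ol{\omega(\theta)}\in\fh_\bC.$$
The terms involving $a_\theta$ lie in $\fh_\bC$. Hence $\Ad(S(y))$ fixes the class of $b_\theta$ in $\fu_\bC/\fh_\bC$. This operator is unipotent, so its logarithm $\ad(\log S(y))$ kills that class. Separating degrees gives $[\delta_j(y),b_\theta]\in\fh$ for all $j\geq1$. We also have $[\delta_j(y),L]\subset\fh$, and so
$$[\delta_j(y),\fu_{1,\R}]\subset\fh.$$
By continuity this holds for every $y\in\operatorname{supp}\nu$. Corollary \ref{cor:deep} gives the same inclusion for the remaining generators $w^\flat$ of $\fh$. Hence $[\fh,\fu_{1,\R}]\subset\fh$.

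\medskip\noindent\emph{Step 4.}
By \eqref{eq:onto}, the space $\fu_{1,\bC}$ is the sum of $L_\bC$ and the commutative subspace $\omega(T_yX)$. Thus $[\fu_{1,\R},\fu_{1,\R}]\subset[L,\fu_{1,\R}]\subset\fh$. So $\fh'=\fu_{1,\R}+\fh$ is a graded subalgebra which contains $\fg_\R$ and agrees with $\fh$ in degrees at least $2$.

Every component of $X(\bC)$ meets $\operatorname{supp}\nu$, and so contains a point where $S\in\exp\fh'_\bC$. By \eqref{eq:factor}, the same then holds at every point. Hence all the elements $\delta_{v,n}(x)$, for $x\in X(\ol\Q)$, lie in $\fh'$. As $m\geq2$, Step 1 shows that $\xi$ kills $\fh'_m=\fh_m$. Therefore $\hh_\xi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
For (1) we induct on $\dim\fu_1$. By Lemma \ref{lem:reduced} we may assume that the system is reduced. If $\dim X=0$, which is the case when $\fu_1=0$, then $\hh_\xi$ is constant and we are done. Otherwise shrink $X$ as above, and suppose that $\hh_\xi$ has no positive lower bound on any dense open set. Then there is a generic sequence with $\hh_\xi(x_n)\to0$. In the bounded case, Proposition \ref{prop:bounded} gives $\hh_\xi=0$.

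In the unbounded case, Proposition \ref{prop:unbounded} shows that the largest negligible subspace is nonzero. Let $\fn\subset\fu$ be the rational subalgebra it generates, and let $\fu'$ be the normalizer of $\fn$ in $\fu$. This is a rational graded subalgebra containing $\fu_1$, and $\log S$ takes values in $\fu'_\bC$ by Lemma \ref{lem:normal}. So $u$ and $S$ induce a Tate system with Lie algebra $\fu'/\fn$. Its Steinberg condition holds because every functional on $\fu'_2/\fn_2$ comes from one on $\fu_2$. The element $\xi$ descends to $\fu'/\fn$ without changing $\hh_\xi$, and the degree one part has become smaller. We conclude by induction.

For (2) we may again assume that $u$ is injective. Let $K\subset\fu_1$ be the annihilator of the letters. Equivalently, $K$ consists of those $w$ such that $\xi$ kills the degree $m$ part of the ideal of $\fg$ generated by $w$. Replace $\fu$ by the quotient of $\fg$ by the ideal generated by $K$. This gives a Steinberg pair with the same $\htop_\xi$, in which the letters are a basis of $\fu_1^\vee$. In particular it has no nonzero negligible subspace. By Lemma \ref{lem:reduced} we may assume that it is reduced. We may also assume that $\dim X>0$, since otherwise (2) is vacuous for large $B$.

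With $H$ as above, we have $1+\sum_ih(f_i)\ll H$. So if (2) failed, there would be a generic sequence with $H_n\to\infty$ and $\htop_\xi(x_n)/H_n^m\to0$. This contradicts Proposition \ref{prop:unbounded}.
\end{proof}

To deduce Theorem \ref{thm:family}, suppose that the second alternative of (1) holds. Use (1) at points where $\sum_ih(f_i(x))<B$, and use (2) together with $\hh_\xi\geq\htop_\xi$ at the others. If the first alternative holds, then $\xi(x)=0$ on $X^\circ$ by Lemma \ref{lem:norm}.\qed

\section{Proof of Theorem \ref{thm:gap}}

There are finitely many choices for the number $r'\leq r$ of terms and for their signs, so we may fix them. The elements in question are then the values $\xi(x)$ of a single combination $\xi$ on the affine space $\mathbb A^{r'(m+2)}_\Q$ of arguments. By Theorem \ref{thm:family}, every irreducible closed subset of this space has a dense open subset on which $\xi(x)$ is either always zero or of height bounded away from zero. By Noetherian induction, finitely many such locally closed subsets cover the space. The least of the resulting lower bounds is the required $\varepsilon(m,r)$.

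If $\xi\in K_{2m-1}(F)\otimes\Q$, then $\xi$ vanishes on brackets. Only the term $k=1$ of \eqref{eq:height} survives, and this gives the bound on regulators.\qed

\end{document}
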